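\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,enumerate}
\usepackage[colorlinks,linktocpage,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calW}{\mathcal{W}}
\newcommand{\calX}{\mathcal{X}}
\newcommand{\calY}{\mathcal{Y}}
\newcommand{\fraka}{\mathfrak{a}}
\newcommand{\bfp}{\mathbf{p}}
\newcommand{\Sigmabar}{\overline{\Sigma}}
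\newcommand{\sigmabar}{\overline{\sigma}}
\newcommand{\hvol}{\widehat{\mathrm{vol}}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\trop}{trop}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Log}{Log}

\title[Skeletons of logarithmic schemes]{Skeletons of logarithmic schemes: the case of log terminal singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By theorems of Thuillier and Ulirsch, the tropicalization map of a logarithmically smooth scheme is a strong deformation retraction onto an extended cone complex. In characteristic zero we extend this to logarithmically flat schemes with Kawamata log terminal strata and $\Q$-Cartier log canonical divisor. The homotopy is canonical, preserves the fibers of the tropicalization map, and commutes with logarithmically smooth morphisms. It is obtained by shrinking affinoid domains in the direction of the valuation of least normalized volume. The corresponding statements for log canonical and for rational singularities are false.
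\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

Let $X$ be a fine and saturated logarithmic scheme, locally of finite type over a trivially valued field. Ulirsch \cite{Uli17} has constructed a functorial tropicalization map $\trop_X\colon X^\beth\to\Sigmabar_X$ from a Berkovich space to an extended cone complex. If $X$ is logarithmically smooth, he identifies it with Thuillier's strong deformation retraction onto the skeleton. In that case the cone complex captures the homotopy type of $X^\beth$.

The homotopy behind this theorem comes from the action of a torus on a local model of $X$. The compactifications and degenerations produced by the minimal model program usually have no toric local models, since their strata are only Kawamata log terminal (klt). In this article we show that the theorem holds for them as well. The torus action is replaced by a tool from the local theory of K-stability: every klt singularity carries a distinguished valuation, the minimizer of the normalized volume. We regard these valuations as a vector field on a space of pointed affinoid domains, and we prove that it integrates to a continuous flow.

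The article is organized as follows. Section \ref{s_overview} describes earlier work and states the results. Sections \ref{s_beth} and \ref{s_volume} collect what we need about analytification and normalized volumes. The flow is defined in Section \ref{s_shrinking}. Its existence and continuity, which are the main points of the article, are proved in Section \ref{s_families}. In Section \ref{s_homotopy} we use it to construct the homotopy. Section \ref{s_trop} compares the outcome with the tropicalization map and ends with counterexamples.

\section{Overview of the results}\label{s_overview}

Throughout, $k$ is a field of characteristic zero with the trivial absolute value.

\subsection{Historical background: Skeletons with and without torus actions}

\subsubsection{} Berkovich used group actions to contract analytic spaces \cite[Section 6.1]{Ber90} and applied this method to poly-stable formal schemes \cite{Ber99}; see \cite{GRW16,Fen21} for pairs. Thuillier \cite{Thu07} treated toroidal embeddings over a trivially valued field, and his construction was extended to stacks in \cite{ACP15,Ran17}. By \cite[Theorem 1.2]{Uli17}, for a logarithmically smooth scheme $X$ the map $\trop_X$ has a section $J_X$ such that $J_X\circ\trop_X$ is Thuillier's retraction. In \cite{Uli19} Ulirsch interprets $\trop_X$ as the analytification of the morphism from $X$ to its Artin fan. We adopt this point of view.

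\subsubsection{} Beyond toric singularities there are two kinds of results. Hrushovski and Loeser \cite{HL16} retract the analytification of any quasi-projective variety onto some polyhedron, which depends on choices. On the other hand, de Fernex, Koll\'ar, and Xu \cite{dFKX17} follow dual complexes through the minimal model program and show, among other things, that the dual complex of a resolution of a klt point is contractible. Nicaise and Xu \cite{NX16} deduce that the analytification of a smooth variety retracts onto the skeleton of a good minimal dlt model; see also \cite{BF19}. These homotopies are composed of Thuillier's homotopy on a resolution and a sequence of collapses. They depend on the resolution and on the run of the program.

\subsection{Skeletons of logarithmically klt schemes}

Let $X$ be a fine and saturated logarithmic scheme locally of finite type over $k$. \'Etale locally it has a strict morphism to an Artin cone
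\[
\calA_P=\big[\Spec k[P]\big/\Spec k[P^{gp}]\big],
\]
and it is \emph{logarithmically flat} if these morphisms are flat \cite{Ols03}. We give the logarithmic strata of $X$ the scheme structure of the preimages of the torus orbits. Then $X$ is logarithmically smooth if and only if it is logarithmically flat with smooth strata. If $X$ is logarithmically flat with normal strata, it is normal, and we write $\partial X$ for the reduced divisor along which the logarithmic structure is non-trivial.

We call $X$ \emph{logarithmically klt} if it is logarithmically flat, its strata are klt, and $K_X+\partial X$ is $\Q$-Cartier. The last condition is automatic for Gorenstein strata. For instance, a logarithmically flat scheme is logarithmically klt if its strata are local complete intersections with rational singularities.

\begin{theorem}\label{thm_main}
Let $X$ be logarithmically klt. Then $\trop_X\colon X^\beth\to\Sigmabar_X$ has a continuous section $J_X$, and there is a canonical homotopy $H_X\colon X^\beth\times[0,1]\to X^\beth$ with the following properties.
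\begin{enumerate}[(i)]
\item It is a strong deformation retraction onto $\mathfrak S(X)=J_X(\Sigmabar_X)$, and $H_X(\cdot,1)=J_X\circ\trop_X$.
\item We have $\trop_X\big(H_X(x,t)\big)=\trop_X(x)$ for all $x$ and $t$.
\item If $g\colon X'\to X$ is logarithmically smooth, then $X'$ is logarithmically klt and $g^\beth$ commutes with the homotopies.
\item If $X$ is logarithmically smooth, then $H_X(\cdot,1)$ is Thuillier's retraction.
\end{enumerate}
\end{theorem}

The skeleton consists of monomial points centered at the generic points of the strata, where $X$ is logarithmically smooth. So the substance of the theorem lies in the homotopy.

\subsection{Families and dlt pairs}

We call a morphism of algebraic stacks over $k$ \emph{klt} if, smooth locally on source and target, it is a flat finitely presented morphism of schemes $X\to Y$ with klt geometric fibers that satisfies Koll\'ar's condition: the reflexive powers $\omega_{X/Y}^{[m]}$, $m\in\Z$, are finitely presented, flat over $Y$, and compatible with base change. This condition always holds for Gorenstein fibers. If $Y$ is reduced and of finite type over $k$, it is equivalent to $K_{X/Y}$ being $\Q$-Cartier \cite[3.1]{Kol23}.

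Theorem \ref{thm_main} is deduced from the next result, in which the base is arbitrary.

\begin{theorem}\label{thm_stack}
For every klt morphism $f\colon\calX\to\calY$ there is a canonical homotopy $H_f\colon\calX^\beth\times[0,1]\to\calX^\beth$ with the following properties, where $\bfp_f=H_f(\cdot,1)$.
\begin{enumerate}[(i)]
\item We have $H_f(x,0)=x$, $H_f(\bfp_f(x),t)=\bfp_f(x)$, and $f^\beth(H_f(x,t))=f^\beth(x)$.
\item Let $\calY'\to\calY$ be any morphism and let $\calX'\to\calX\times_\calY\calY'$ be smooth. Then $(\calX')^\beth\to\calX^\beth$ commutes with the homotopies of $\calX'\to\calY'$ and of $f$.
\item If the geometric fibers of $f$ are non-empty and connected, then $\bfp_f=J_f\circ f^\beth$ for a continuous section $J_f$ of $f^\beth$.
\end{enumerate}
\end{theorem}

The theorem also applies to divisorially log terminal (dlt) pairs whose boundary components are not Cartier.

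\begin{corollary}\label{cor_dlt}
Let $k$ be algebraically closed and let $(X,\sum_iD_i)$ be a dlt pair in which the $D_i$ are $\Q$-Cartier prime divisors. Let $\Sigmabar$ be the extended cone over its dual complex, and let $\trop\colon X^\beth\to\Sigmabar$ be the map recording the valuations of the $D_i$. Then $\trop$ has a continuous section, and there is a canonical strong deformation retraction of $X^\beth$ onto its image that preserves every fiber of $\trop$.
\end{corollary}

For a $\Q$-factorial dlt degeneration over a curve one may restrict this homotopy to the locus where a uniformizer has valuation one. In particular, the non-Archimedean SYZ fibration \cite{NXY19} of such a minimal model is a fiberwise deformation retraction.

\subsection{The idea of the construction}

A point of $\calX^\beth$ gives a family $W$ over a valuation ring, namely a fiber of $f$, together with a section $w$. We join $w$ to the Gauss point of the affinoid generic fiber $D$ of $W$ through the Gauss points of a nested family of domains $D(t)\ni w$. If $W$ is smooth, these are the polydiscs of radius $t$, as in Berkovich's construction. In general, at each time $t$ we shrink $D(t)$ with the weights prescribed by the minimizing valuation of its reduction at $w$. In well-chosen coordinates the weights stay constant for a while, and when they change, the normalized volume strictly increases. This permits an induction, which we carry out in families.

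Iterated rescalings of this kind are known from the bubbling of K\"ahler--Einstein metrics \cite{Sun23,dBS24}. Odaka \cite{Oda24} constructs them algebraically for one-parameter families, building on Langton's method of semistable reduction in the form given in \cite{AHH23}. The rescaling idea is theirs. What we add is the description as a unique flow, its continuity over an arbitrary base, and the application to skeletons.

\subsection{Complements and limitations}

Example \ref{ex_sharp} shows that in Theorem \ref{thm_main} klt singularities cannot be replaced by Gorenstein log canonical ones, that rational singularities do not suffice, and that logarithmic flatness cannot be omitted. We do not know whether the $\Q$-Cartier hypothesis is needed. The proof relies on Theorem \ref{thm_known} below and gives nothing new in positive characteristic.

\section{Analytification of algebraic stacks -- a reminder}\label{s_beth}

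\subsection{The space $\calX^\beth$}
A \emph{large field} is a complete algebraically closed non-Archimedean extension $K$ of $k$ with $|K^\ast|=\R_{>0}$. We write $R$ for its valuation ring. Any two valued extensions of a valued field over $k$ embed compatibly into a large field. Since $R$ is strictly henselian, a smooth $R$-stack with non-empty special fiber has a section.

For an algebraic stack $\calX$ over $k$, let $\calX^\beth$ be the set of objects of $\calX(R)$, for varying large $K$, up to isomorphism and extension of $K$. For $T=\Spec A$ this is the compact Hausdorff space of multiplicative seminorms on $A$ that are bounded by $1$. In general $\calX^\beth$ carries the finest topology for which all maps $T^\beth\to\calX^\beth$ with $T$ affine are continuous. For stacks locally of finite type over $k$ this is the topological space used in \cite{Thu07,Uli17,Uli19}.

\begin{lemma}\label{lem_quot}
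If $\calX'\to\calX$ is smooth and surjective, then $(\calX')^\beth\to\calX^\beth$ is a quotient map, and so is its product with $[0,1]$.
\end{lemma}

\begin{proof}
Every affine scheme $T$ over $\calX$ has a smooth affine cover $T'\to T$ that lifts to $\calX'$. The map $(T')^\beth\to T^\beth$ is a surjection of compact Hausdorff spaces, hence a quotient map. This gives the first claim. The second follows because $[0,1]$ is locally compact.
\end{proof}

\subsection{Gauss points}
Let $D$ be a reduced affinoid space over a large field. We write $\calO(D)^\circ$ for the ring of functions of supremum norm at most $1$ and $\widetilde D$ for the canonical reduction. If $\widetilde D$ is irreducible, the supremum norm is multiplicative. It defines the \emph{Gauss point} of $D$, which is the only point reducing to the generic point of $\widetilde D$ \cite[Proposition 2.4.4]{Ber90}.

Let $W$ be an affine flat $R$-scheme of finite presentation with integral special fiber. The generic fiber $W_\eta$ of its formal completion is such an affinoid space, and its canonical reduction is the special fiber of $W$ \cite[Section 6.4.3]{BGR84}. An \'etale morphism of such schemes induces isomorphisms between the residue classes of closed points of the special fibers \cite[Lemma 4.4]{Ber99}.

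\section{Normalized volumes -- a reminder}\label{s_volume}

\subsection{The minimizing valuation}
Let $V$ be an affine variety of dimension $n\geq1$ over an algebraically closed field of characteristic zero, and let $p$ be a closed point at which $V$ is klt. For a real valuation $v$ centered at $p$, write $\fraka_\lambda(v)=\{g\in\calO(V)\mid v(g)\geq\lambda\}$. Let $\gr_v$ be the associated graded ring and $A(v)$ the log discrepancy. Following C.~Li \cite{Li18}, set
\[
\vol(v)=\lim_{\lambda\to\infty}\frac{n!}{\lambda^n}\dim\calO(V)/\fraka_\lambda(v),\qquad \hvol(v)=A(v)^n\vol(v),
\]
with $\hvol(v)=\infty$ if $A(v)=\infty$. The infimum of $\hvol$ is the \emph{local volume} of $(V,p)$.

\begin{definition}
A \emph{pointed family} of dimension $n$ is a flat finitely presented morphism $W\to T$ of affine $k$-schemes with a section $e$, whose geometric fibers are integral, Gorenstein, klt, and of dimension $n$. For $y\in T$ we write $\nu(y)$ for the local volume of the geometric fiber over $y$ at the section.
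\end{definition}

A Gorenstein singularity is klt if and only if it is rational \cite[Corollary 5.24]{KM98}. Hence, for a flat morphism of $k$-schemes of finite type, the set of points at which the fiber is Gorenstein and klt is open \cite{Elk78}. We will use the following known results.

\begin{theorem}\label{thm_known}\leavevmode
\begin{enumerate}[\rm(V1)]
\item The local volume is positive, and it is attained by a unique valuation $v$ with $A(v)=n$, called the \emph{minimizer} \cite{Li18,Blu18,Xu20,XZ21}. Consequently the ideals $\fraka_\lambda(v)$, like the local volume, are compatible with \'etale morphisms of germs and with extensions of the algebraically closed ground field.
\item For the minimizer $v$, the ring $\gr_v$ is finitely generated. The cone $\Spec\gr_v$ is klt of dimension $n$, and its local volume at the vertex equals that of $(V,p)$ \cite{XZ25,LX18}.
\item Let $u$ be any valuation centered at $p$ such that $\Spec\gr_u$ is a Gorenstein klt variety of dimension $n$. Then $A(u)$ is the degree of a homogeneous generator of the canonical module of $\gr_u$ \cite[Section 2]{LX18}.
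\item For a pointed family over a base of finite type over $k$, the function $\nu$ takes finitely many values \cite{Xu20}, and the sets $\{\nu\leq c\}$ are closed \cite{BL21}.
\item Let $k$ be algebraically closed, and let $W\to T$ be a pointed family over a smooth curve with $\nu$ constant. For every $\lambda>0$ there is an ideal $\fraka_\lambda\subseteq\calO(W)$ such that $\calO(W)/\fraka_\lambda$ is finite and flat over $T$, and such that $\fraka_\lambda$ restricts on each closed fiber to the ideal $\fraka_\lambda(v)$ of the minimizer \cite{Che24}.
\item For fixed $n$ and $\epsilon>0$, only finitely many numbers $\geq\epsilon$ are local volumes of $n$-dimensional klt singularities \cite{XZ24,LiuX19}.
\end{enumerate}
\end{theorem}

\subsection{Weighted coordinates}
Let $x_1,\dots,x_N\in\calO(V)$ and $\xi_1,\dots,\xi_N\in\R_{>0}$, and give the monomial $x^\alpha$ the \emph{weight} $\langle\xi,\alpha\rangle$. We call $(x,\xi)$ \emph{weighted coordinates} of $(V,p)$ if, for every $\lambda>0$, the ideal $\fraka_\lambda(v)$ of the minimizer is generated by the monomials of weight at least $\lambda$. If $V$ is a point, we use the empty system.

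\begin{lemma}\label{lem_coord}
Suppose that the $x_i$ generate the maximal ideal of $p$ and that their initial forms generate $\gr_v$. Put $\xi_i=v(x_i)$, or $\xi_i=1$ if $x_i=0$. Then $(x,\xi)$ are weighted coordinates.
\end{lemma}

\begin{proof}
Let $\mathfrak b_\lambda$ be the ideal generated by the monomials of weight at least $\lambda$. The values of $v$ on $\calO(V)$ form a discrete set, so subtracting initial forms gives $\fraka_\lambda(v)=\mathfrak b_\lambda+\fraka_\mu(v)$ for all $\mu\geq\lambda$. By Izumi's inequality \cite{Li18}, $\fraka_\mu(v)$ lies in any given power of the maximal ideal for large $\mu$, and hence in $\mathfrak b_\lambda$.
\end{proof}

In particular, weighted coordinates exist by (V2).

\begin{lemma}\label{lem_product}
Weighted coordinates of $(V,p)$, together with the coordinate $z$ of $\A^1$ with weight $1$, are weighted coordinates of $(V\times\A^1,(p,0))$.
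\end{lemma}

\begin{proof}
This is clear for $n=0$. For $n\geq1$, the minimizer $v'$ of the product is invariant under scaling $z$, by uniqueness. Each term of $\sum g_iz^i$ is a linear combination of rescalings of this polynomial. Therefore $v'(\sum g_iz^i)=\min_i(u(g_i)+ia)$ for a valuation $u$ centered at $p$ and some $a>0$. Any valuation of this form has log discrepancy $A(u)+a$ and volume $\vol(u)/a$. Its normalized volume is thus $\hvol(u)(1+c)^{n+1}/c$, where $c=a/A(u)$. This is minimal exactly when $u$ minimizes $\hvol$ and $c=1/n$. The normalization $A(v')=n+1$ gives $A(u)=n$ and $a=1$.
\end{proof}

\section{Shrinking an affinoid space}\label{s_shrinking}

Let $K$ be a large field. A \emph{klt affinoid} is a reduced $K$-affinoid space $D$ with a point $w\in D(K)$ such that $\widetilde D$ is irreducible, Gorenstein, and klt. \emph{Weighted coordinates} on it are functions $x_i\in\calO(D)^\circ$ with weights $\xi_i$ whose reductions are weighted coordinates of $(\widetilde D,\widetilde w)$. For $0<s\leq1$ they define the affinoid domain
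\[
B_D(s)=\big\{z\in D\ \big|\ |x_i|_z\leq s^{\xi_i}\text{ for all }i\big\}.
\]
For $s<1$ it lies in the residue class of $\widetilde w$.

\begin{lemma}\label{lem_germ}
Any two systems of weighted coordinates define the same domains $B_D(s)$ for all $s$ sufficiently close to $1$.
\end{lemma}

\begin{proof}
Let $(x',\xi')$ be a second system. We can write $x_i'=\sum_\alpha c_\alpha x^\alpha+\epsilon_i$ with $c_\alpha\in\calO(D)^\circ$, $\langle\xi,\alpha\rangle\geq\xi_i'$, and $\|\epsilon_i\|<1$. If $s^{\xi_i'}\geq\|\epsilon_i\|$ for all $i$, the domain defined by $x$ is contained in the one defined by $x'$. The other inclusion follows by symmetry.
\end{proof}

\begin{definition}\label{def_shrinking}
A \emph{shrinking} of $(D,w)$ is an increasing family of affinoid domains $D(t)\ni w$, $0<t\leq1$, with $D(1)=D$, such that
\begin{enumerate}[(a)]
\item every $(D(t),w)$ is a klt affinoid;
\item for every $t$ we have $D(st)=B_{D(t)}(s)$ for all $s\leq1$ sufficiently close to $1$;
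\item $D(t)=\bigcap_{t'>t}D(t')$ for every $t<1$.
\end{enumerate}
We write $\gamma_w(t)$ for the Gauss point of $D(t)$ and put $\gamma_w(0)=w$.
\end{definition}

\begin{lemma}\label{lem_unique}
A klt affinoid has at most one shrinking. The base change of a shrinking to a larger large field is a shrinking.
\end{lemma}

\begin{proof}
Given two shrinkings, let $t_0$ be the infimum of all $t$ such that they agree on $[t,1]$. Suppose that $t_0>0$. They agree at $t_0$ by (c), and hence slightly below $t_0$ by (b) and Lemma \ref{lem_germ}. This is a contradiction. The second claim follows from (V1), because reduction commutes with extensions of the algebraically closed field $K$.
\end{proof}

A pointed family $(W,w)$ over $\Spec R$ gives a klt affinoid $(W_\eta,w)$.

\begin{lemma}\label{lem_smooth}
Let $g\colon(W',w')\to(W,w)$ be a smooth morphism of pointed families over $R$. If $W_\eta$ has a shrinking, then so does $W'_\eta$, and $g(\gamma_{w'}(t))=\gamma_w(t)$ for all $t$. If $g$ is an open immersion and $W'_\eta$ has a shrinking, then so does $W_\eta$.
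\end{lemma}

\begin{proof}
Suppose first that $g$ is \'etale and that $\widetilde w'$ is the only preimage of $\widetilde w$. Then $g$ identifies the residue classes of these points, and weighted coordinates pull back to weighted coordinates by (V1). Transporting the domains with $t<1$ therefore turns a shrinking of either space into a shrinking of the other.

Next, let $\DD(t)$ be the closed disc of radius $t$. If $D(t)$ is a shrinking of $W_\eta$, then $D(t)\times\DD(t)^d$ is a shrinking of $(W\times\A^d)_\eta$ at $(w,0)$, by Lemma \ref{lem_product}.

In general there are an affine open neighborhood $W''$ of $w'$ and a pointed morphism $W''\to W\times\A^d$ over $W$ such that the first case applies both to this morphism and to $W''\subseteq W'$. So $W'_\eta$ has a shrinking with $g(D'(t))=D(t)$ for $t<1$, and this gives $g(\gamma_{w'}(t))=\gamma_w(t)$. For $t=1$ the equality holds because $g$ is dominant on special fibers.
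\end{proof}

\section{Shrinking in families}\label{s_families}

\subsection{The statement}
Let $(W\to T,e)$ be a pointed family and let $b\in\calO(W)$. For $y\in T(R)$ put $D_y=(W_y)_\eta$. If $D_y$ has a shrinking at $e(y)$, we set
\[
\phi(y,t)=|b|_{\gamma_{e(y)}(t)}.
\]
By Lemma \ref{lem_unique} this only depends on the image of $y$ in $T^\beth$.

\begin{theorem}\label{thm_family}
Every $D_y$ has a shrinking, and $\phi$ is continuous on $T^\beth\times[0,1]$.
\end{theorem}

The assertion for a triple $(W,e,b)$ is inherited by its pullbacks. By Lemma \ref{lem_smooth} it is unaffected if we replace $W$ by an affine open neighborhood of the section. It can be checked on an \'etale cover of $T$ by Lemma \ref{lem_quot}, and likewise on $T\otimes_k\overline k$ and on $T_{red}$. Finally, every triple is pulled back from a base of finite type over $k$, since the conditions on the fibers are constructible.

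So in the rest of this section \emph{$k$ is algebraically closed and $T$ is reduced and of finite type over $k$}. We also assume $n\geq1$, as there is nothing to prove for $n=0$. Note that $\phi(y,1)$ is the supremum norm of $b$ on $D_y$ and is defined without reference to a shrinking.

\begin{lemma}\label{lem_gauss}
The function $\phi(\cdot,1)$ is continuous on $T^\beth$.
\end{lemma}

\begin{proof}
The fibers are generically smooth. Hence there are finitely many affine open subsets $U\subseteq W$, each \'etale over $\A^n_T$, whose images cover $T$. Let $\partial^\alpha b$ denote the partial derivatives of $b$ on $U$. We claim that
\[
\phi(y,1)=\max_\alpha|\partial^\alpha b|_z
\]
for every $z\in U(R)$ with image $y$. Indeed, $(U_y)_\eta$ contains the Gauss point of $D_y$. On $(U_y)_\eta$ either $b=0$, or $b=cb'$ with $|c|=\phi(y,1)$ and $b'$ of norm $1$. All derivatives of $b'$ have norm at most $1$. The reduction of $b'$ is a non-zero function on a smooth variety in characteristic zero, so one of its derivatives does not vanish at $\widetilde z$. This proves the claim.

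Finitely many of the $\partial^\alpha b$ generate the same ideal of $\calO(U)$ as all of them. So the right-hand side is continuous on $U^\beth$, and we conclude by Lemma \ref{lem_quot}.
\end{proof}

\subsection{Graded families}\label{s_graded}
Let $\Lambda\subseteq\R$ be a finitely generated subgroup, and put $\TT=\Spec k[\Lambda]$. Consider a polynomial ring $k[a,x]$ in variables $a_l$ and $x_1,\dots,x_N$ with degrees in $\Lambda$, where $\deg x_i=\xi_i>0$. An element $\chi\in\TT(K)=\Hom(\Lambda,K^\ast)$ acts on points by multiplying each coordinate of degree $\lambda$ by $\chi(\lambda)$.

A \emph{graded family} is a pointed family $\calW\to S$, with section $x=0$, of the form
\[
S=\{a\in\overline S\mid h(a,0)\neq0\},\qquad \calW=\{F_1=\dots=F_r=0,\ h\neq0\}\subseteq S\times\A^N.
\]
Here $\overline S$ is a reduced closed $\TT$-stable subscheme of $\Spec k[a]$, the $F_j\in k[a,x]$ are homogeneous, and $h\in k[a,x]$ is homogeneous of degree $0$. Let $Z\subseteq S$ be the common zero set of the $a_l$ of positive degree, and define a continuous function $\rho\colon S^\beth\to[0,1]$ by
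\[
\rho(y)=\max\big\{|a_l|_y^{1/\deg a_l}\ \big|\ \deg a_l>0\big\},
\]
with $\max\emptyset=0$. The center of $y$ lies in $Z$ if and only if $\rho(y)<1$.

Let $y\in S(R)$, and let $s>0$ satisfy $\rho(y)\leq s\leq1$. Choose $\chi\in\TT(K)$ with $|\chi(\lambda)|=s^\lambda$ for all $\lambda$, and put $y_s=\chi^{-1}\cdot y$. The coordinates of $y_s$ lie in $R$, and $h$ is invariant. Hence $y_s\in S(R)$, we have $\rho(y_s)=\rho(y)/s$, and $\chi$ induces an isomorphism
\begin{equation}\label{eq_rescale}
D_{y_s}\xrightarrow{\ \sim\ }\big\{z\in D_y\ \big|\ |x_i|_z\leq s^{\xi_i}\text{ for all }i\big\}.
\end{equation}
Thus the weighted balls of radius at least $\rho(y)$ in $D_y$ are again members of the family.

\begin{proposition}\label{prop_model}
Let $y_0\in T(k)$ and $\nu_0=\nu(y_0)$. After replacing $T$ by an \'etale neighborhood of $y_0$ and $W$ by an affine neighborhood of the section, the triple $(W,e,b)$ is pulled back from a graded family $\calW\to S$ and a polynomial $b\in k[a,x]$ of degree $0$ such that
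\begin{enumerate}[(i)]
\item $(x,\xi)$ are weighted coordinates on every geometric fiber over $Z$, and
\item $\nu>\nu_0$ on $S-Z$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: Equations.} After shrinking $W$ and $T$, the fiber $V=W_{y_0}$ has trivial canonical sheaf. Let $v$ be its minimizer and put $C=\Spec\gr_v$. Choose generators $x_1,\dots,x_N$ of the $\calO(T)$-algebra $\calO(W)$ that vanish on the section and whose restrictions to $V$ satisfy the hypothesis of Lemma \ref{lem_coord}. Let $\xi_i$ be their weights, and put $\Lambda=\sum\Z\xi_i$. By that lemma, the ideal of $C$ in $k[x]$ is generated by the parts of lowest weight of the elements of the ideal of $V$.

We can therefore choose generators $F=(F_1,\dots,F_r)$ of the ideal of $W$ in $\calO(T)[x]$ such that
\[
F_j(y_0)=f_j+(\text{terms of weight}>d_j),
\]
where $f_j$ is homogeneous of weight $d_j\in\Lambda$ and the entries of $f=(f_1,\dots,f_r)$ generate the ideal of $C$. If $F_j(y_0)=0$, we take $f_j=0$ and $d_j=0$. No $F_j$ has a constant term.

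We say that a monomial $x^\alpha$ in the $j$-th entry of an $r$-tuple has \emph{depth} $d_j-\langle\xi,\alpha\rangle$. Let $L$ be the finite-dimensional space of $r$-tuples without constant terms all of whose monomials have positive depth. It is graded by depth.

\smallskip
\emph{Step 2: A normal form.} Let $G$ be the group of transformations $F\mapsto M\cdot(F\circ\varphi)$ of $r$-tuples, where
\begin{itemize}
\item $\varphi$ is a substitution $x_i\mapsto x_i+(\text{non-constant terms of weight}<\xi_i)$, and
\item $M=1+(m_{jl})$ is a matrix in which all terms of $m_{jl}\in k[x]$ have weight $<d_j-d_l$.
\end{itemize}
This is a unipotent algebraic group. It preserves the affine space $f+L$, and it is normalized by $\TT$, which acts on tuples through the depth and fixes $f$. Its Lie algebra $\mathfrak g$ is graded accordingly, and $\mathfrak gf\subseteq L$ is a graded subspace. Choose a graded complement $L'$.

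Consider the morphism $G\times T\to L/L'$ that sends $(g,y)$ to the class of the part of positive depth of $g\cdot F(y)$. It vanishes at $(1,y_0)$. If $\theta\in\mathfrak g$ is homogeneous and raises depth by $\delta$, then $\theta F(y_0)$ is the sum of $\theta f$ and terms of depth less than $\delta$. By induction on the depth, the differential $\mathfrak g\to L/L'$ is surjective. So the zero locus of the morphism is smooth over $T$ at $(1,y_0)$.

Over an \'etale neighborhood of $y_0$ we thus find $g\in G(T)$ with $g(y_0)=1$ such that the part of positive depth of $g\cdot F$ lies in $L'$. Replace $F$ by $g\cdot F$. This only changes the embedding of $W$ and the generators of its ideal, and it changes nothing over $y_0$.

\smallskip
\emph{Step 3: The graded family.} Represent $b$ by a polynomial $F_0\in\calO(T)[x]$, and put $d_0=0$. For every monomial $x^\alpha$ occurring in $F_j$, $0\leq j\leq r$, introduce a variable $a_{j\alpha}$ of degree $d_j-\langle\xi,\alpha\rangle$. The coefficients of the $F_j$ define a morphism $T\to\Spec k[a]$. Let $\overline S$ be the closure of the union of the $\TT$-translates of its image.

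From now on $F_j$ denotes the universal polynomial $\sum_\alpha a_{j\alpha}x^\alpha$, which is homogeneous of degree $d_j$. Put $b=F_0$ and
\[
\overline\calW=\{F_1=\dots=F_r=0\}\subseteq\overline S\times\A^N.
\]
The pullback of $\overline\calW$ to $T$ is $W$. At every point of $\overline S$, the part of positive depth of $(F_1,\dots,F_r)$ lies in $L'$.

Choose a homomorphism $\ell\colon\Lambda\to\Z$ that preserves the signs of the degrees of all variables, and write $c\mapsto c^\ell$ for the corresponding one-parameter subgroup of $\TT$. The coordinates of positive degree vanish at $y_0$. Hence $o=\lim_{c\to0}c^{-\ell}y_0$ exists. It is a fixed point of $\overline S$, and its fiber is $C$.

We claim that $\overline\calW\to\overline S$ is flat along $C$. By upper semicontinuity, all fibers have dimension at least $n$ at the origin. Pull the family back to a discrete valuation ring centered at $o$. The closure of the generic fiber is flat. Its special fiber is a closed subscheme of dimension at least $n$ of the base change of $C$, which is integral of dimension $n$, so the two are equal. The ideal of this closure therefore vanishes modulo the uniformizer. Being killed by a power of the uniformizer, it is zero. Since $\overline S$ is reduced, the claim follows from the valuative criterion of flatness \cite[11.8.1]{EGA}.

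Next, $C$ is Gorenstein. Indeed, the pullback of $\overline\calW$ along the map $\A^1\to\overline S$, $c\mapsto c^{-\ell}y_0$, is flat over $\A^1$ with klt fibers, so it is normal and Cohen--Macaulay. The complement of the principal prime divisor $C$ in it is $V\times\G_m$, which has trivial canonical class. Hence the total space has trivial canonical class, so it is Gorenstein, and so is $C$.

Consider the open subset of $\overline\calW$ where the morphism is flat with Gorenstein klt fibers of dimension $n$. In it, the union of the connected components of fibers that meet the section is open \cite[15.6.5]{EGA}. This union is a $\TT$-stable neighborhood of the fixed point $(o,0)$. The ideal of its complement is homogeneous, and homogeneous functions of non-zero degree vanish at a fixed point. So the neighborhood contains a set $\{h\neq0\}$ with $\deg h=0$ and $h(o,0)\neq0$. This defines a graded family $\calW\to S$.

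Since $h(y_0,0)=h(o,0)$, a neighborhood of $y_0$ maps to $S$. By the same argument we may shrink $S$ to lie in any given $\TT$-stable open neighborhood of $o$. We have $\nu(o)=\nu_0$ by (V2), so by (V4) we may assume that $\nu\geq\nu_0$ on $S$.

\smallskip
\emph{Step 4: Proof of (i).} Over the fixed locus $S^\TT$ we have $h=h(a,0)$, and $\calW$ is a flat family of Gorenstein cones. Their Hilbert functions and the degrees of the generators of their canonical modules are locally constant. After removing the connected components of $S^\TT$ that do not contain $o$, these agree with those of $C$.

Let $y$ be a geometric point of $Z$, and put $y^0=\lim_{c\to0}c^{-\ell}y\in S^\TT$. Filter the local ring of $\calW_y$ at the origin by the ideals generated by the monomials of weight at least $\lambda$. The associated graded ring is a quotient of $\calO(\calW_{y^0})$. It has dimension $n$, because the colengths grow like $\lambda^n$. Since $\calO(\calW_{y^0})$ is a domain of dimension $n$, the two rings are equal. So the filtration comes from a valuation $u$. We have $\vol(u)=\vol(v)$, and $A(u)=A(v)=n$ by (V3). Hence $\hvol(u)=\nu_0\leq\nu(y)$, and $u$ is the minimizer.

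\smallskip
\emph{Step 5: Proof of (ii).} The set $\{\nu=\nu_0\}$ is closed and $\TT$-stable. As we may remove its irreducible components not containing $o$, it suffices to show that every component $Y$ through $o$ lies in $Z$.

Suppose that $Y\not\subseteq Z$. A curve in $Y$ through $o$ gives a point $y\in Y(R)$ centered at $o$ with $0<\rho(y)<1$. At the center of $y_{\rho(y)}\in Y(R)$ the coordinates of negative degree vanish, those of degree zero are the same as at $o$, and those of positive degree do not all vanish. These conditions are locally closed, so some $q\in Y(k)$ satisfies them. Its tuple of equations $F=(F_1(q),\dots,F_r(q))$ lies in $f+L'$ and is different from $f$.

The map $c\mapsto c^\ell q$ extends to a morphism $\A^1\to Y$ sending $0$ to $o$. We apply (V5) to the induced family. Let $v_q$ be the minimizer of $\calW_q$, and let $k[x]_{<\lambda}$ be the span of the monomials of weight less than $\lambda$. This space surjects onto the fiber of the vector bundle $\calO/\fraka_\lambda$ at $c=0$, which is $\calO(C)_{<\lambda}$ by Step 4. It therefore surjects onto the fiber at some $c\neq0$, and by the torus action onto the fiber at $c=1$. So
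\begin{equation}\label{eq_jets}
k[x]_{<\lambda}\longrightarrow\calO(\calW_q)/\fraka_\lambda(v_q)
\end{equation}
is surjective, and its target has dimension $\dim\calO(C)_{<\lambda}$.

The kernel of \eqref{eq_jets} contains the span of the $x^\alpha F_j$ with $\langle\xi,\alpha\rangle+d_j<\lambda$. Since $F_j$ is the sum of $f_j$ and terms of smaller weight, this span has codimension at most $\dim\calO(C)_{<\lambda}$. Hence it is equal to the kernel.

By the surjectivity of \eqref{eq_jets} for $\lambda=\xi_i$, there are polynomials $\varphi_i\in x_i+k[x]_{<\xi_i}$ with $v_q(\varphi_i)\geq\xi_i$. They have no constant terms. The polynomial $f_j\circ\varphi-F_j$ lies in $k[x]_{<d_j}$ and maps to $\fraka_{d_j}(v_q)$. By the description of the kernel it equals $\sum_lm_{jl}F_l$ with $m_{jl}\in k[x]_{<d_j-d_l}$. Thus $f\circ\varphi=M\cdot F$, and $F$ lies in the orbit $Gf$.

In characteristic zero the tangent space of $Gf$ at $f$ is $\mathfrak gf$, and $\mathfrak gf\cap L'=0$. So $f$ is an isolated point of $Gf\cap(f+L')$. But this intersection is $\TT$-stable and contains $F$. It therefore contains the non-constant curve $c\mapsto c^\ell F$ through $f$, which is a contradiction.
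\end{proof}

\subsection{Existence and continuity}

\begin{proof}[Proof of Theorem \ref{thm_family}]
We show that, for every triple of dimension $n$ and every $y_0\in T(k)$, the theorem holds over an \'etale neighborhood of $y_0$. By (V6) we may use descending induction on $\nu_0=\nu(y_0)$. So the theorem is known for all families on which $\nu>\nu_0$. It suffices to treat the graded family of Proposition \ref{prop_model}, and for this family the theorem is known over $S-Z$.

\emph{Existence.} Let $y\in S(R)$. For $t\geq\rho(y)$, $t>0$, put
\[
D_y(t)=\big\{z\in D_y\ \big|\ |x_i|_z\leq t^{\xi_i}\text{ for all }i\big\}.
\]
By \eqref{eq_rescale} this is isomorphic to the klt affinoid $D_{y_t}$. If $t>\rho(y)$, the center of $y_t$ lies in $Z$. By Proposition \ref{prop_model}(i) the $x_i$ are then weighted coordinates on $D_{y_t}$, so condition (b) of Definition \ref{def_shrinking} holds at $t$. Condition (c) is clear.

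This finishes the construction if $\rho(y)=0$. Otherwise put $s=\rho(y)$. Then $y_s$ is an $R$-point of $S-Z$, so $D_{y_s}$ has a shrinking. For $t\leq s$ let $D_y(t)$ be the image of $D_{y_s}(t/s)$ under \eqref{eq_rescale}. Together these domains form a shrinking of $D_y$.

\emph{Continuity.} Put $s=s(y,t)=\max\{t,\rho(y)\}$. Since $b$ has degree $0$, the construction gives
\begin{equation}\label{eq_recursion}
\phi(y,t)=\phi(y_s,t/s)\qquad\text{whenever }s>0.
\end{equation}
This holds for every choice of $\chi$ in the definition of $y_s$. After extending $K$, take for $\chi$ the point defined by the norm $\sum c_\lambda[\lambda]\mapsto\max|c_\lambda|s^\lambda$ on $K[\Lambda]$. Then $y_s\in S^\beth$ is the seminorm
\[
\sum_\lambda g_\lambda\longmapsto\max_\lambda|g_\lambda|_y\,s^{-\lambda},
\]
where $g_\lambda\in\calO(S)$ is homogeneous of degree $\lambda$. It depends continuously on $(y,s)$.

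The open set $\{s>0\}$ is the union of its two closed subsets $\{t\geq\rho(y)\}$ and $\{t\leq\rho(y)\}$. On the first we have $t/s=1$, so \eqref{eq_recursion} is continuous by Lemma \ref{lem_gauss}. On the second $y_s$ lies in the subspace $(S-Z)^\beth=\{\rho=1\}$, so \eqref{eq_recursion} is continuous by induction.

Finally, $b(a,x)-b(a,0)$ lies in the ideal generated by the $x_i$, and $|x_i|\leq s^{\xi_i}$ on $D_y(t)$. Therefore
\[
\big|\phi(y,t)-|b(a,0)|_y\big|\leq\max_is(y,t)^{\xi_i}
\]
for all $(y,t)$. This proves continuity at the points with $s=0$.
\end{proof}

\begin{example}
Consider the surfaces $x_1x_2=x_3^3+ax_3^2$ with the origin as section. For $a=0$ the minimizer has weights $(3,3,2)$, so $\deg a=2$ and $\rho=|a|^{1/2}$. For $a\neq0$ it has weights $(2,2,2)$. The shrinking is given by $|x_3|\leq t^2$ and $|x_1|,|x_2|\leq t^2\max\{t,|a|^{1/2}\}$. For $0<|a|<1$, the singularity of the reduction changes from $A_2$ to $A_1$ at $t=|a|^{1/2}$. Ordinary balls would not work here: for $a=0$ their reduction $x_1x_2=0$ is reducible.
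\end{example}

\section{Constructing the homotopy}\label{s_homotopy}

\subsection{The Gorenstein case}
Let $f\colon\calX\to\calY$ be a klt morphism with Gorenstein fibers. A morphism $x\colon T\to\calX$ from an affine scheme gives a section of $\calX_T=\calX\times_\calY T$ over $T$. A \emph{pointed chart} at $x$ is a pointed family $(W\to T,e)$ with a smooth $T$-morphism $W\to\calX_T$ that takes $e$ to this section.

Pointed charts exist smooth locally on $T$. Indeed, the section lifts locally to an affine scheme $W$ that is smooth over $\calX_T$. The union of the connected components of the fibers meeting the lift is open \cite[15.6.5]{EGA}, and locally on $T$ it contains an affine neighborhood of the lift. In particular, there is a pointed chart $(W,w)$ at every $x\in\calX(R)$. By Theorem \ref{thm_family} it has a shrinking.

\begin{definition}
The point $H_f(x,t)\in\calX^\beth$ is the image of $\gamma_w(t)\in W_\eta\subseteq W^\beth$.
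\end{definition}

Two pointed charts $W$ and $W'$ at $x$ receive smooth morphisms from a third, namely a pointed chart of $W\times_{\calX_R}W'$. By Lemmas \ref{lem_smooth} and \ref{lem_unique}, the map $H_f$ is well defined on $\calX^\beth\times[0,1]$.

\begin{lemma}\label{lem_component}
Let $y\in\calY(R)$, and let $x$ and $x'$ be sections of the fiber $\calX_y$ that meet the same connected component of its special fiber. Then $\bfp_f(x)=\bfp_f(x')$.
\end{lemma}

\begin{proof}
Choose pointed charts $W$ and $W'$ at $x$ and $x'$. The component is normal, hence irreducible, so $W\times_{\calX_y}W'$ has non-empty special fiber. This special fiber is generically smooth, so there is a section over $R$. It makes both $W$ and $W'$ into pointed charts at one point $x''$. The Gauss points of $W_\eta$ and $W'_\eta$ do not depend on the sections. Hence $\bfp_f(x)=\bfp_f(x'')=\bfp_f(x')$.
\end{proof}

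\begin{proof}[Proof of Theorem \ref{thm_stack} for Gorenstein fibers]
Choose a smooth cover of $\calX$ by affine schemes $T$ that admit pointed charts $W\to T$. By Theorem \ref{thm_family}, the map
\[
T^\beth\times[0,1]\longrightarrow W^\beth,\qquad(y,t)\longmapsto\gamma_{e(y)}(t),
\]
is continuous. Its composition with $W^\beth\to\calX^\beth$ is the pullback of $H_f$. So $H_f$ is continuous by Lemma \ref{lem_quot}.

The first and last identities in (i) hold by construction. For the second, let $(W,w)$ be a pointed chart at $x$. Over a larger field the Gauss point of $W_\eta$ becomes a section $w'$, which gives a pointed chart at $\bfp_f(x)$. The domains of its shrinking contain $w'$, so $|b|_{\gamma_{w'}(t)}\geq|b|_{w'}$ for all $b\in\calO(W)$. The right-hand side is the supremum norm of $b$, so equality holds. Hence $H_f(\bfp_f(x),t)=\bfp_f(x)$.

In the situation of (ii), a pointed chart at an $R$-point of $\calX'$ is also a pointed chart at its image in $\calX$. This proves (ii).

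In the situation of (iii), the smooth locus of $f$ surjects onto $\calY$. So $f^\beth$ is a quotient map by Lemma \ref{lem_quot}. By Lemma \ref{lem_component}, $\bfp_f$ is constant on its fibers. Thus $\bfp_f=J_f\circ f^\beth$ with $J_f$ continuous, and $J_f$ is a section by (i).
\end{proof}

\subsection{The general case}

\begin{proof}[Proof of Theorem \ref{thm_stack}]
For a klt morphism of schemes $X\to Y$, consider the canonical covering stack of Abramovich and Hassett \cite{AH11},
\[
X^\dagger=\Big[\Spec_X\bigoplus_{m\in\Z}\omega_{X/Y}^{[m]}\Big/\G_m\Big].
\]
By Koll\'ar's condition it is flat over $Y$ and its formation commutes with base change. It does not change if $\omega_{X/Y}$ is tensored with a line bundle, so its formation also commutes with smooth pullback on $X$. For a klt morphism of stacks these covers therefore descend to a morphism $\calX^\dagger\to\calX$.

Locally $X^\dagger=[X'/\mu_m]$ and $X=X'/\mu_m$, where $X'$ is the cyclic cover given by a trivialization of $\omega_{X/Y}^{[m]}$. The fibers of $X'\to Y$ are the corresponding covers of the fibers of $X\to Y$, so they are Gorenstein and klt \cite[5.19--5.24]{KM98}.

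For a large field we have $X(R)=X'(R)/\mu_m$. So every $R$-point of $\calX$ has a lift to $\calX^\dagger$ that is unique up to isomorphism. For affine $X$ the map $(X')^\beth\to X^\beth$ is a quotient map by compactness. It follows that $(\calX^\dagger)^\beth\to\calX^\beth$ is a homeomorphism. We define $H_f$ by transporting the homotopy of $\calX^\dagger\to\calY$. The geometric fibers of $\calX^\dagger$ and $\calX$ over $\calY$ are homeomorphic, so all assertions, as well as Lemma \ref{lem_component}, follow from the Gorenstein case.
\end{proof}

\section{Comparison with tropicalization}\label{s_trop}

\subsection{Logarithmically klt schemes}
Let $\Log_k$ be Olsson's stack of logarithmic structures. The morphisms $\calA_P\to\Log_k$ are \'etale \cite[Corollary 5.25]{Ols03}. For a sharp fine and saturated monoid $P$ and a large field, the isomorphism classes in $\calA_P(R)$ form the set
\[
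\Hom(P,R)/\Hom(P^{gp},R^\ast)=\Hom(P,\R_{\geq0}\cup\{\infty\})=\sigmabar_P.
\]
The resulting continuous bijection $\calA_P^\beth\to\sigmabar_P$ is a homeomorphism, since its source is quasi-compact. A strict morphism $U\to\calA_P$ induces the tropicalization map $\trop_U\colon U^\beth\to\sigmabar_P$ (compare \cite[Theorem 1.1]{Uli19}).

\begin{proof}[Proof of Theorem \ref{thm_main}]
The geometric fibers of a chart $U\to\calA_P$ are torus torsors over base changes of unions of strata, so they are klt. The relative canonical divisor is $K_U+\partial U$, as one sees on the logarithmically smooth locus, whose complement has codimension at least two. Since $\calA_P$ is reduced, the charts are klt morphisms, and so is $X\to\Log_k$. Let $H_X$ be the homotopy of this morphism, and put $\bfp_X=H_X(\cdot,1)$. By Theorem \ref{thm_stack}(ii), it is compatible with the homotopy of every \'etale chart $U\to\calA_P$. This gives (ii).

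Call a strict \'etale morphism $U\to X$ with a strict morphism $U\to\calA_P$, where $P$ is sharp, \emph{small} if the preimage of every torus orbit is non-empty and connected. Then $U$ has a unique closed stratum, as in \cite{ACP15}, and $P=\Gamma(U,\overline M_U)$.

Small charts cover $X$ and every scheme \'etale over it. Indeed, near a given point $z$ choose a chart that sends $z$ to the closed orbit. The preimage of an orbit closure contains $z$, and it is normal because it is flat with normal fibers over a normal stack. After removing its components that do not contain $z$, it is irreducible. By flatness the preimage of the orbit is a non-empty open subset of it.

By its construction \cite[Section 6.2]{Uli17}, $\trop_X$ is the colimit of the maps $\trop_U\colon U^\beth\to\sigmabar_P$ over all small charts. Each $\trop_U$ is a quotient map by Lemma \ref{lem_quot}, since the smooth locus of $U\to\calA_P$ surjects onto $\calA_P$.

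Let $x,x'\in U^\beth$ have the same tropicalization. Their centers lie in one stratum $E$. Since $E$ is connected, we can lift them to points of $(U\otimes\overline k)^\beth$ whose centers lie in the same component of $E\otimes\overline k$. Over a large field containing $\overline k$, these lifts are sections of one fiber of $U\to\calA_P$. The special fiber is a torus torsor over the base change of $E$, so both sections meet the same component of it. Lemma \ref{lem_component} gives $\bfp_U(x)=\bfp_U(x')$.

Hence $\bfp_U=J_U\circ\trop_U$ for a continuous section $J_U$ of $\trop_U$. The maps $\bfp_U$ and $\trop_U$ are compatible with morphisms of small charts, and $\trop_U$ is surjective. So the $J_U$ are compatible as well. Their colimit is a continuous section $J_X$ with $J_X\circ\trop_X=\bfp_X$. Together with Theorem \ref{thm_stack}(i) this proves (i).

A logarithmically smooth morphism $X'\to X$ has, \'etale locally, compatible charts for which $U'\to U\times_{\calA_P}\calA_{P'}$ is smooth \cite[Theorem 4.6 and Corollary 5.25]{Ols03}. So $U'\to\calA_{P'}$ is klt, and (iii) follows from Theorem \ref{thm_stack}(ii).

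For (iv), suppose first that $X$ is an affine toric variety. The fiber of the morphism to its Artin cone over an $R$-point is the torus, and $\bfp_X(x)$ is the translate of $x$ by the Gauss point of the torus. This is the monomial seminorm $\sum c_p\chi^p\mapsto\max|c_p||\chi^p|_x$, as in \cite{Thu07}. For general logarithmically smooth $X$, (iii) shows that \'etale toric charts map the image of $\bfp_X$ into the toric skeleton. So $\bfp_X(x)$ lies in Thuillier's skeleton. It has the same tropicalization as $x$, and $\trop_X$ is injective on that skeleton by \cite[Theorem 1.2]{Uli17}. Hence the two retractions agree.
\end{proof}

\subsection{Divisorially log terminal pairs}

\begin{proof}[Proof of Corollary \ref{cor_dlt}]
Let $D_1,\dots,D_r$ be the boundary components, and put
\[
\calX=\Big[\Spec_X\bigoplus_{m\in\Z^{r+1}}\calO_X\big(m_0K_X+\textstyle\sum_im_iD_i\big)\Big/\G_m^{r+1}\Big].
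\]
Locally $\calX=[X'/\Gamma]$, where $X'\to X=X'/\Gamma$ is a finite abelian cover that is \'etale over the smooth locus, and $K_{X'}$ and the preimages $D_i'$ are Cartier. As in the proof of Theorem \ref{thm_stack}, we have $\calX^\beth=X^\beth$.

The pair $(X',\sum D_i')$ is dlt by \cite[Proposition 5.20]{KM98}, and $X'$ is klt and Gorenstein. Every non-empty intersection $\bigcap_{i\in I}D_i'$ has codimension $|I|$. So local equations of the $D_i'$ define a flat morphism to an affine space near their common zeros. The intersections are Gorenstein and generically reduced, hence reduced. By adjunction \cite[Theorems 4.16 and 4.19]{Kol13} they are normal, and they are klt outside the remaining $D'_j$.

Let $\calA$ be the Artin fan glued from one cone $\calA_{\N^I}$ for each component of each $\bigcap_{i\in I}D_i$. Then $\calA^\beth=\Sigmabar$, and the divisors define a morphism $\calX\to\calA$ that induces $\trop$. We have just seen that it is flat with Gorenstein klt fibers. These fibers are torus torsors over the open strata, so they are non-empty and connected. Now apply Theorem \ref{thm_stack}.
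\end{proof}

\subsection{Counterexamples}

\begin{example}\label{ex_sharp}
Let $X$ be a normal variety over $\mathbb C$ with a single singular point and the trivial logarithmic structure. It is logarithmically flat, and $\Sigmabar_X$ is a point. Let $Y\to X$ be a resolution that is an isomorphism over the smooth locus and whose exceptional locus $E$ is a simple normal crossings divisor. Then $X^\beth=Y^\beth/E^\beth$.

The homotopy of $(Y,E)$ preserves $E^\beth$, which is the preimage of $\Sigmabar_Y-\Sigma_Y$. It therefore induces a deformation retraction of $X^\beth$ onto the one-point compactification of $\Sigma_Y$. This space is the suspension of the dual complex of $E$.
\begin{enumerate}[(i)]
\item A cusp singularity of a surface is Gorenstein and log canonical, and its dual complex is homotopy equivalent to a circle. So $X^\beth$ has the homotopy type of a $2$-sphere.
\item There is an isolated rational singularity whose dual complex is homotopy equivalent to $\R\mathbb P^2$ \cite{Pay13}. For it $H_2(X^\beth,\Z)=\Z/2$.
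\end{enumerate}
In neither case is $\trop_X$ a homotopy equivalence. Finally, the standard logarithmic point has a smooth stratum but is not logarithmically flat, and its tropicalization map is not even surjective.
\end{example}

\end{document}
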